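\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{probs}[thm]{Problems}
\DeclareMathOperator{\csp}{CSP}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sg}{Sg}
\newcommand{\sd}{\leq_{\mathrm{sd}}}
\newcommand{\bbD}{\mathbb{D}}

\title[A uniform algorithm for Taylor algebras]{A uniform constraint satisfaction problem algorithm for Taylor algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Payne gave a constraint satisfaction algorithm for certain algebras with a $2$-semilattice quotient. Bulatov and Zhuk later proved that every finite idempotent algebra with a Taylor operation is tractable, but their algorithms run in polynomial time only when the domain is fixed. We give one algorithm which solves every instance whose relations have an idempotent Taylor polymorphism. It runs in polynomial time when the domain and the relations are part of the input, and it does not need to be given the polymorphism. We also show that the existence of such a polymorphism can be decided in polynomial time. In particular, the tractable side of the dichotomy for cores is uniformly tractable and can be recognized in polynomial time.
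\end{abstract}

\maketitle

\section{Introduction}

An instance of the constraint satisfaction problem asks for values, taken from a finite set $D$, which can be assigned to some variables so that specified tuples of variables land in specified relations. If the relations must come from a structure $\bbD$, the problem is called $\csp(\bbD)$. Bulatov, Jeavons and Krokhin showed in \cite{bjk} that for a core $\bbD$ this problem is ${\bf NP}$-complete unless $\bbD$ has an idempotent Taylor polymorphism. They conjectured that it is in ${\bf P}$ otherwise.

One approach to the conjecture was to combine local consistency with the few subpowers algorithm of \cite{immvw}. Payne \cite{payne} proved that an algebra is tractable if it has a congruence whose classes lie in a tractable variety, together with a binary term which is a $2$-semilattice operation on the quotient, is the first projection in that variety, and satisfies $x(yz)\approx x(zy)$. Semilattices of Maltsev blocks are treated in \cite{maroti,smb,mmmp}. The whole conjecture was proved by Bulatov \cite{bulatov} and Zhuk \cite{zhuk}.

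These theorems leave two questions open. The first concerns uniformity. The running times of both general algorithms depend exponentially on $|D|$, and one would like a single algorithm which is polynomial in the instance and $\bbD$ together; see \cite[Problem 1]{zhuk} and \cite{bhz,bw}. The second is whether the existence of an idempotent Taylor polymorphism can be decided in polynomial time; see \cite{cl,bw}. Both are listed as open in \cite{bw}, even for Maltsev polymorphisms. Deli\'c and Syed \cite{ds} have since announced a recognition algorithm in the Maltsev case. Our main result answers the second question, and answers the first for all structures with an idempotent Taylor polymorphism, which includes all cores on the tractable side of the dichotomy. Relations are always given as lists of tuples.

\begin{thm}\label{mainthm}
There are deterministic polynomial time algorithms for the following two tasks.
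\begin{enumerate}
\item Given a finite relational structure $\bbD$, decide whether it has an idempotent Taylor polymorphism, and if so construct one of arity four.
\item Given a structure $\bbD$ which has an idempotent Taylor polymorphism, and an instance of $\csp(\bbD)$, find a solution or report that there is none.
\end{enumerate}
\end{thm}

Thus one polynomial bounds the running time for all finite idempotent Taylor algebras at once. The next statement follows quickly.

\begin{cor}\label{maincor}
Let $\Sigma$ be a fixed finite set of linear identities whose satisfaction by idempotent operations implies the existence of a Taylor term. One can decide in polynomial time whether a finite structure has idempotent polymorphisms satisfying $\Sigma$, and construct them if it does. This applies to Maltsev operations, and to edge, cyclic and weak near unanimity operations of any fixed arity.
\end{cor}

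The proof does not use the dichotomy theorem, but it borrows from both of its proofs. Stable subuniverses are a version of the notion in Brady's notes \cite{brady}, which comes from Zhuk's strong subalgebras. Lemma~\ref{pins} is a variant of the intersection property in \cite{zhuk2}. Condition (B) in Section~\ref{obssection} is a weak form of Bulatov's block-minimality and Zhuk's irreducibility, and Theorem~\ref{tame} plays the role of Zhuk's analysis of crucial instances. Retracting an instance by polynomials is an idea of Mar\'oti \cite{maroti}. Constructing a polymorphism piece by piece, with the help of an algorithm that needs one, was done for conservative structures by Carbonnel \cite{carbonnel}.

Sections~\ref{algsection} and \ref{cspsection} collect background, and Section~\ref{stablesection} develops stable elements. Section~\ref{witnesssection} shows how to obtain new solutions from known ones, and Section~\ref{obssection} describes what can prevent a partial solution from extending. Section~\ref{givensection} combines these to solve instances when a polymorphism is supplied. Section~\ref{mainsection} finds the polymorphism and completes the proof of Theorem~\ref{mainthm}. Corollary~\ref{maincor} is proved in Section~\ref{corsection}.

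\section{Algebra}\label{algsection}

A \emph{Siggers operation} is an idempotent operation satisfying $s(a,r,e,a)\approx s(r,a,r,e)$. A finite idempotent algebra has a Taylor term if and only if it has a Siggers term \cite{kmm}. We fix a Siggers operation $s$ on a finite set $D$. All algebras are finite members of the variety generated by $(D;s)$, and we denote an algebra and its universe by the same letter.

We view $R\sd A\times B$ as a bipartite graph. Two vertices are \emph{linked} if they are in the same component, and $R$ is linked if it is connected. Being linked restricts to a congruence on each side, its \emph{link congruence}. A \emph{tolerance} is a reflexive symmetric subuniverse of $A^2$.

The centralizer of a congruence $\mu$ is written $(0:\mu)$, and $\mu$ is abelian if $\mu\leq(0:\mu)$. The following facts are reviewed in \cite[Section 2]{willard2}. Our variety has a term $m$ which is a Maltsev operation on every class of every abelian congruence. Its abelian algebras are affine. A reflexive subuniverse of $A^2$ contained in an abelian congruence is a congruence. In particular, if $\mu$ is a minimal abelian congruence, then any pair of distinct $\mu$-related elements can be mapped to any pair in $\mu$ by a unary polynomial.

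\begin{prop}[Willard {\cite[Corollary 4.8]{willard1}}]\label{difference}
Let $\mu$ be an abelian congruence of $A$ and let $\zeta=(0:\mu)$. Regard $\mu$ as a subalgebra of $A^2$. Let $\delta:\mu\to\partial A$ be the quotient map by the congruence generated by the pairs $((a,a),(b,b))$ with $(a,b)\in\zeta$. For $K=a/\zeta$ put $0_K=\delta(a,a)$. Then $\delta(a,b)=0_K$ only if $a=b$, and $\delta(a,b)\mapsto a/\zeta$ is a homomorphism onto $A/\zeta$ with abelian kernel. If $\mu$ is minimal, then $\partial A$ is subdirectly irreducible, and this kernel is both its monolith and the centralizer of its monolith.
\end{prop}

\begin{lem}\label{centralizer}
Let $P$ be subdirectly irreducible with monolith $\nu$, and let $(a,b)\in\nu$ with $a\neq b$. Then $(x,x')\in(0:\nu)$ if and only if every binary polynomial $p$ satisfies
\[p(x,a)=p(x,b)\iff p(x',a)=p(x',b).\]
\end{lem}

\begin{proof}
The condition defines a congruence $\kappa\geq(0:\nu)$. If $\nu$ is abelian, every pair in $\nu$ is a polynomial image of $(a,b)$, so $\kappa$ centralizes $\nu$. Otherwise, by \cite[Theorem 2.8 and Lemma 4.15]{hm}, a polynomial maps $\{a,b\}$ onto a two-element trace on which some polynomial is a semilattice operation. The two elements of the trace are not $\kappa$-related. Hence $\nu\nleq\kappa$, and $\kappa=0$.
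\end{proof}

By \cite{bbbkz}, the algebra $(D;s)$ has a minimal Taylor reduct. We fix one, and with it a reduct of every algebra in the variety. It is used only in proofs and is never computed. A nonempty subuniverse $C$ of the reduct of $A$ is \emph{absorbing} if some ternary term $g$ of the reduct takes a value in $C$ whenever two of its arguments are in $C$. An algebra with no proper absorbing subuniverse is \emph{absorption free}.

\begin{prop}[{\cite[Sections 4 and 5]{bbbkz}}]\label{absorption}
The following hold for finite algebras in the variety of a minimal Taylor algebra.
\begin{enumerate}
\item One ternary term witnesses all absorbing subuniverses of a given algebra.
\item If $A$ and $B$ are absorption free and $R\sd A\times B$ is linked, then $R=A\times B$.
\item If $H\sd B\times Z$ and $Z$ is absorption free, then the \emph{left centre} $\{b:\{b\}\times Z\subseteq H\}$ is empty or absorbing.
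\end{enumerate}
\end{prop}

Part (2) refines the Absorption Theorem of Barto and Kozik \cite{bk}.

\section{Constraint satisfaction problems}\label{cspsection}

We allow each variable $x$ to have its own domain $P_x$, and a polymorphism then consists of an operation on each domain. Siggers operations on disjoint sets extend to a Siggers operation on their union: send every tuple meeting two of the sets to one fixed element. So this generality is harmless.

We may also assume that all relations are at most binary. Given $\bbD$, take the disjoint union of $D$ and the relations of $\bbD$. Equip it with these sets as unary relations and with the graphs of the coordinate projections. A Siggers polymorphism of either structure yields one of the other. Instances are translated by adding a variable for each constraint.

Following \cite{payne}, a \emph{standard $(2,3)$-instance} has relations $R_{xy}\sd P_x\times P_y$ for all variables $x,y$, where $R_{xx}$ is equality, $R_{yx}=R_{xy}^{-1}$, and every pair in $R_{xy}$ extends to a triangle on any third variable. In polynomial time, consistency checking turns a binary instance into a standard one, possibly empty, with the same solutions. For a set $I$ of one, two or three variables, $R_I$ denotes the set of solutions of the restriction to $I$. It projects onto $R_{I'}$ whenever $I'\subseteq I$.

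A variable $y$ \emph{carries} a quotient $P_x/\alpha$ if $R_{yx}$ induces a map $P_y\to P_x/\alpha$. Quotients $P_x/\alpha$ and $P_y/\beta$ are \emph{matched} if $R_{xy}$ induces a bijection between them. Since pairs extend to triangles, matching is an equivalence relation, and matched quotients are carried by the same variables.

A \emph{$3$-edge operation} satisfies $e(y,y,x,x)\approx e(y,x,y,x)\approx e(x,x,x,y)\approx x$.

\begin{prop}[\cite{immvw}]\label{edge}
A binary instance which is given with a $3$-edge polymorphism can be solved in time polynomial in the sizes of the instance and its domains.
\end{prop}

We comment on the dependence on the domain, whose size we call $n$. The algorithm of \cite{immvw} is polynomial in $n$ once it has the three auxiliary operations of \cite[Lemma 2.13]{bimmvw}; see also \cite{carbonnel}. Let $u_j(x,y,z)$ be the $j$th iterate of $x\mapsto e(y,x,y,z)$, and let $d_j(x,y)=u_j(y,x,x)$. With $N=n!$, these operations can be taken to be $u_N$, $d_N$ and $e(d_{N-1}(x,y),d_{N-1}(x,z),x,x)$. Repeated squaring computes them in polynomial time.

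\section{Stable elements}\label{stablesection}

Up to the end of Lemma~\ref{helly}, all algebraic notions refer to the minimal Taylor reducts. The results apply to the original algebras, whose subuniverses and homomorphisms are also subuniverses and homomorphisms of the reducts.

\begin{dfn}
A \emph{cut} of $A$ is a fibre of a homomorphism onto a nontrivial simple absorption free algebra. A \emph{step} of $A$ is an absorbing subuniverse or a cut. A subuniverse is \emph{stable} if it can be reached from $A$ by a sequence of steps. An element $a$ is stable if $\{a\}$ is, and $\St(A)$ is the set of stable elements.
\end{dfn}

\begin{lem}\label{basic}\hspace{1cm}
\begin{enumerate}
\item Every absorbing subuniverse meets every cut. If $S$ is a step and $B$ is stable, then $S\cap B$ is empty, all of $B$, or a step of $B$ of the same kind as $S$.
\item A nonempty intersection of stable subuniverses is stable in each of them. For stable $B$ we have $\St(B)=B\cap\St(A)\neq\varnothing$. Preimages of stable subuniverses under surjections are stable.
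\item If $\St(A)\subseteq T\leq A$, then $\St(A)\subseteq\St(T)$.
\item In an abelian algebra every proper step is a cut and every element is stable.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q:A\to Z$ define a cut. An absorbing subuniverse has absorbing image, so $q$ maps it onto $Z$. If $q':A\to Z'$ defines another cut, the image of $A$ in $Z\times Z'$ is a bijection or the full product, by Proposition~\ref{absorption}(2). This proves (1) when $B$ is a step. Induction along the sequences of steps gives (1) and the statement about intersections. Preimages of steps are steps. A nontrivial algebra has a proper step, since if it is absorption free, then so are its simple quotients. This gives (2), and (4) follows because affine algebras are absorption free. In (3), $T$ meets every stable subuniverse, so intersecting a sequence of steps with $T$ gives a sequence of steps.
\end{proof}

\begin{lem}\label{centre}
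Let $Z$ be simple and absorption free, and suppose $H\sd B\times Z$ is not the graph of a map $B\to Z$. Then the left centre of $H$ is absorbing and contains $\St(B)$.
\end{lem}

\begin{proof}
Let $C$ absorb $B$ with witness $g$, and put $H_C=H\cap(C\times Z)$. It projects onto $Z$, because its projection is absorbing. Suppose it is a graph. Choose $(b,z),(b,z')\in H$ with $z\neq z'$, and $(c,z),(c',z')\in H_C$. The elements $g(b,c,c)$, $g(c',b,c)$ and $g(c',c',b)$ are in $C$, so each has one neighbour. Thus
\[z=g(z',z,z)=g(z',z',z)=z',\]
a contradiction. So the hypotheses pass to absorbing subuniverses of $B$.

Repeating this until the left side is absorption free, and using Proposition~\ref{absorption}(2), shows that the left centre is nonempty. It is therefore absorbing, and meets every cut. Hence the hypotheses pass to cuts as well. They then hold for $\{b\}$ whenever $b$ is stable.
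\end{proof}

Call $N\leq A$ \emph{semistable} if it is the image of a stable subuniverse under a surjection onto $A$. Here is the example we need. If $H_j\sd A\times P_j$ and $p_j\in\St(P_j)$, then
\[\{c\in A:(c,p_j)\in H_j\text{ for all }j\}\]
is empty or semistable. To see this, work in the algebra of all tuples $(c,(x_j)_j)$ with $(c,x_j)\in H_j$.

\begin{lem}\label{images}
A surjective homomorphism $A\to B$ maps $\St(A)$ onto $\St(B)$. An element of a subdirect product is stable if and only if its coordinates are. If $N\leq A$ is semistable, then $\St(N)=N\cap\St(A)$.
\end{lem}

\begin{proof}
Let $\psi:A\to B$ be onto and $a\in\St(A)$. We show that $\psi(a)$ is stable by induction on $|A|$. Let $S$ be a proper step containing $a$, so that $\psi(a)\in\St(\psi S)$. If $S$ is absorbing, so is $\psi S$. Otherwise $S$ is a fibre of some $q:A\to Z$, and we put $H=(\psi,q)(A)$. If $H$ is a graph, $\psi S$ is a cut. If not, apply Lemma~\ref{centre} to $\{(x,z):(\psi(x),z)\in H\}$. It shows that $\psi(a)$ is in the left centre $L$ of $H$. As $L$ absorbs both $\psi S$ and $B$, we get $\psi(a)\in\St(L)\subseteq\St(B)$. The remaining statements follow from this and Lemma~\ref{basic}(2).
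\end{proof}

We will use Lemmas~\ref{basic} and \ref{images} without comment.

\begin{lem}\label{paths}
Let $\tau$ be a tolerance of $A$ and let $N$ be semistable. Two stable elements of $N$ which are joined by a $\tau$-path in $A$ are joined by one in $\St(N)$.
\end{lem}

\begin{proof}
By pulling $\tau$ back we may assume that $N$ is stable, and by induction that it is a step. The paths of a given length form a subdirect power of $A$. Hence a path $x_0,\dots,x_n$ with stable ends can be replaced by one with the same ends and all vertices stable. The same is true inside $N$, so it is enough to find any path in $N$.

If $N$ is absorbing, concatenate the paths $g(x_0,x_0,x_j)$, $g(x_0,x_j,x_n)$ and $g(x_j,x_n,x_n)$. Suppose $N$ is a fibre of $q:A\to Z$. We may assume $\tau\nsubseteq\ker q$. Relate a three-vertex path $(x,y,x')$ to $q(w)$ whenever $w$ is adjacent to all three vertices. This relation is subdirect, and constant paths show that it is not a graph. By Lemma~\ref{centre}, every stable three-vertex path has a common neighbour in $N$, which can be chosen stable. Start with $w_0=x_0$, and let $w_{j+1}$ be such a neighbour of $(w_j,x_j,x_{j+1})$. Then $w_0,\dots,w_n,x_n$ is a path in $N$.
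\end{proof}

\begin{lem}\label{rect}\hspace{1cm}
\begin{enumerate}
\item Let $R\sd A\times A'$, and let $a\in\St(A)$ and $b\in\St(A')$ be linked. If $b$ has a neighbour in the class of $a$ under an abelian congruence, then $(a,b)\in R$.
\item Let $R\sd A_1\times A_2\times A_3$ and $a_i\in\St(A_i)$, and suppose each pair $(a_i,a_j)$ is in the corresponding projection of $R$. If $a_1$ is linked to $(a_2,a_3)$, then $(a_1,a_2,a_3)\in R$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with an observation about linked stable elements $a$ and $b$ of any $R\sd A\times A'$. Let $B$ be stable, and let $C\ni a$ be a cut of $B$ defined by $q:B\to Z$. \emph{If $b$ has a neighbour in $B$, then it has one in $C$.} Indeed, $b$ has a stable neighbour $a'\in B$, and $b$ is stable in the first projection of
\[H=\{(y,q(x)):(x,y)\in R,\ x\in B\}.\]
If $H$ is not a graph, use Lemma~\ref{centre}. If it is a graph, apply Lemma~\ref{paths} to the tolerance of having a common neighbour. This joins $a$ to $a'$ inside $B$, so $q(a)=q(a')$.

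For (1), apply the observation along a sequence of cuts from the congruence class to $\{a\}$.

Suppose (2) fails. On the way from $A_1$ to $\{a_1\}$ there is a step at which the last neighbours of $(a_2,a_3)$ are lost. By the observation it is absorbing. Let $B_1\supset C_1$ be its preimage in $R$. Let $C_2$ and $C_3$ be the fibres over $a_2$ and $a_3$. Move each of them up its sequence of steps as far as possible, keeping $C_1\cap C_2\cap C_3$ empty. The three sets meet pairwise, so $C_2$ and $C_3$ end up as proper steps of their predecessors $B_2$ and $B_3$.

In $B_1\cap B_2\cap C_3$, the traces of $C_1$ and $C_2$ are nonempty and disjoint. By Lemma~\ref{basic}(1), $C_2$ is absorbing in $B_2$. Likewise $C_3$ is absorbing in $B_3$. So $B_1\cap B_2\cap B_3$ has three absorbing subuniverses which meet pairwise and have no common element. Applying their common witness to elements of the pairwise intersections gives a contradiction.
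\end{proof}

\begin{lem}\label{helly}
Let $\mu$ be a congruence of $A$ and let $E\in\St(A/\mu)$. Let $H_j\sd A\times P_j$, $p_j\in\St(P_j)$ and $N_j=\{c\in E:(c,p_j)\in H_j\}$. Suppose the link congruence $\lambda_j$ of each $H_j$ on $A$ satisfies $\lambda_j\wedge\mu\in\{0,\mu\}$. If $N_i\cap N_j\neq\varnothing$ for all $i,j$, then the sets $N_j$ have a common stable element.
\end{lem}

\begin{proof}
The intersection is semistable if it is nonempty. Suppose $N_1,\dots,N_n$ is a minimal family with empty intersection. Then $n\geq3$ and no member is a singleton, so $\mu\leq\lambda_1$. Consider the ternary relation consisting of all
\[(x_1,\ x_2,\ (x_3,\dots,x_n,c/\mu))\quad\text{with }(c,x_j)\in H_j\text{ for all }j.\]
An element of $N_1$ and an element of $N_2\cap\dots\cap N_n$ are $\lambda_1$-related. Hence $p_1$ is linked to $(p_2,(p_3,\dots,p_n,E))$, which contradicts Lemma~\ref{rect}(2).
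\end{proof}

We now return to the original algebras. Only the word ``stable'' continues to refer to the reducts.

A \emph{pin} on an algebra $T$ is a condition $\varphi(t)=a$, where $\varphi:T\to P$ is a homomorphism and $a\in\St(\varphi T)$. Suppose $P$ is subdirectly irreducible with monolith $\nu$. To \emph{weaken} the pin is to impose it only modulo $\nu$. In an unsatisfiable family, the pin is \emph{tight} if weakening it makes the family satisfiable and the map $T\to P/(0:\nu)$ is onto. The kernel of this map is the \emph{centralizer} of the pin. The pin is \emph{abelian} if $\nu$ is.

\begin{lem}\label{pins}
Consider a minimal unsatisfiable family of $n\geq2$ pins, at least one of them tight. Suppose $n\geq3$ or some tight pin is abelian. Then all the tight pins are abelian and have the same centralizer, and it contains the kernel of every pin.
\end{lem}

\begin{proof}
Write the pins as $\varphi_i(t)=a_i$. Enlarge the kernels of the pins which are not tight as far as possible while keeping the family unsatisfiable. Choose $t_i$ satisfying all pins except the $i$th, and put $b_i=\varphi_i(t_i)$. For a tight pin we arrange that $(a_i,b_i)\in\nu_i$.

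Let $\lambda_i$ be the link congruence on $\varphi_iT$ of the relation between $\varphi_i(t)$ and $(\varphi_j(t))_{j\neq i}$. Then $(a_i,b_i)\notin\lambda_i$. For $n\geq3$ this is Lemma~\ref{rect}(2), with the other pins put in two groups. For $n=2$, Lemma~\ref{rect}(1) says that $a_1$ and $a_2$ are not linked, which gives it for both values of $i$.

We claim that for every unary polynomial $g$ of $\varphi_iT$,
\begin{equation}\label{faithful}
(g(a_i),g(b_i))\in\lambda_i\quad\text{implies}\quad g(a_i)=g(b_i).
\end{equation}
If the kernel of the pin was maximized, then $\lambda_i=0$. If the pin is tight and nonabelian, then $\varphi_iT=P_i$, and again $\lambda_i=0$. Suppose it is tight and abelian, and that \eqref{faithful} fails. Drop the index, and put $\zeta=(0:\nu)$ and $K=a/\zeta$. Some polynomial of $P$ maps $(g(a),g(b))$ to $(a,b)$. Replace its constants by $\zeta$-related elements of $\varphi T$. The new polynomial maps $(g(a),g(b))$ to a pair in $\lambda\cap\nu$ with the same image under $\delta$ as $(a,b)$. The relation
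\[\{(\delta(x,x'),x):(x,x')\in\lambda\cap\nu,\ x\in K\}\]
has abelian first projection. It is linked, since $0_K$ is adjacent to all of $K\cap\varphi T$. By Lemma~\ref{rect}(1), there is $(a,b')\in\lambda\cap\nu$ with $\delta(a,b')=\delta(a,b)$. Then
\[\delta(b',b)=m(\delta(a,b),\delta(a,b'),\delta(b',b'))=0_K.\]
So $b=b'$ and $(a,b)\in\lambda$, a contradiction.

Now let $g$ be a unary polynomial of $T$ which identifies $a_j$ with $b_j$. Then $g(t_i)$ and $g(t_j)$ agree under every pin except possibly the $i$th. By \eqref{faithful}, $g$ identifies $a_i$ with $b_i$. Hence the condition in Lemma~\ref{centralizer}, with $p$ ranging over polynomials of $T$, defines the same congruence $\kappa$ of $T$ for each pair $(a_i,b_i)$. It contains every $\ker\varphi_i$. It is the centralizer of each tight pin, because changing constants within classes of $(0:\nu_i)$ does not affect whether a polynomial identifies $a_i$ with $b_i$.

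Finally, let pin $i$ be tight. If $i,j,k$ are distinct, then $(t_i,t_k)\in\ker\varphi_j\leq\kappa$. If $n=2$ and the other pin $k$ is tight and abelian, then again $(t_i,t_k)\in\kappa$. In either case $(b_i,a_i)\in(0:\nu_i)$, so $\nu_i$ is abelian.
\end{proof}

\section{New solutions from old ones}\label{witnesssection}

For a set $G$ of solutions, write $G(x)$ for its set of values at $x$.

\begin{prop}\label{witness}
There is a polynomial time algorithm with the following behaviour. Its input is a binary instance with a Siggers polymorphism, a nonempty set $G$ of solutions, and prescribed values for some variables. It either fails or returns a solution with the prescribed values. It does not fail if there is a solution $t$ with the prescribed values such that $t(x)\in\St(\Sg G(x))$ for all $x$.
\end{prop}

\begin{proof}
Restrict each domain to $\Sg G(x)$, and enlarge $G$ within $\Sg G$ so that $G(x)=P_x$ for all $x$. A \emph{polynomial of the instance} is obtained from a term by substituting members of $G$ for some variables. It is a polymorphism, and we store its table on each domain.

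We first show how to decide the instance with two prescribed values $a_1,a_2$, both stable. For any $g_1,g_2,g_3\in\Sg G$, we claim there is a polynomial $p$ such that the four maps sending $y$ to
\begin{equation}\label{four}
p(g_1,g_1,y,y),\quad p(g_2,y,g_2,y),\quad p(y,y,y,g_3),\quad p(y,y,y,y)
\end{equation}
all fix $a_1$ and $a_2$. Project to the two variables concerned, and let $C$ be generated by $G$ and $a=(a_1,a_2)$. Then $a\in\St(C)$. Let $R\sd C^4$ be generated by the tuples $(g,g,g,g)$ for $g\in G$, together with
\[(g_1,g_2,a,a),\quad(g_1,a,a,a),\quad(a,g_2,a,a),\quad(a,a,g_3,a).\]
Treat the last two coordinates as one. Lemma~\ref{rect}(2) gives $(a,a,a,a)\in R$, which is the claim. Generating $R$ finds $p$ in polynomial time. If the prescribed values are not stable, this search may be unsuccessful, and we then report failure.

We maintain a unary polynomial $e=e^2$ which fixes $a_1$ and $a_2$, starting with the identity. Put $U_x=e(P_x)$. For each $g_1,g_2,g_3\in e(G)$, find $p$ and form the maps \eqref{four} for $ep$. If one of them, say $h$, does not permute some $U_x$, replace $e$ by the idempotent power of $he$ and start again. This decreases $\sum|U_x|$, so eventually all these maps are permutations. It suffices to solve the instance restricted to the sets $U_x$. Composing $ep$ with the inverse of its fourth map gives an idempotent polymorphism $p'$ of that instance. The first three maps $h_1,h_2,h_3$ of $p'$ are still permutations.

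Index the arguments of a $7$-ary operation by the nonzero $w\in\{0,1\}^3$. Say it is \emph{$i$-good} for a pair $(c,b)$ if it returns $c$ when the arguments with $w_i=0$ are $c$ and the others are $b$. Take three pairs $(c_i,b_i)$, each inside some $U_x$. Choose $g_i\in e(G)$ taking the value $b_i$ there, and put $c_i'=h_i^{-1}(c_i)$. This element lies in the set $S_i$ generated by $b_i$ and $c_i$ under $p'$. By idempotence, the triples in $\prod\{b_i,c_i\}$ with some coordinate equal to $b_i$ generate all triples in $\prod S_i$ with that property. Applying $p'$ to
\[(b_1,b_2,c_3'),\quad(b_1,c_2',c_3'),\quad(c_1',b_2,c_3'),\quad(c_1',c_2',b_3)\]
gives $(c_1,c_2,c_3)$. So we can compute an idempotent polymorphism which is $i$-good for $(c_i,b_i)$ for $i=1,2,3$.

We pass from three pairs to three lists of pairs by an induction in the style of \cite{horowitz}. Let $q$ be good for lists $L_1,L_2,L_3$, and suppose we wish to add $(c,b)$ to $L_1$. Let $b'$ be the value of $q$ on the corresponding arguments. Let $q'$ be good for $\{(c,b')\},L_2,L_3$. Define $q''((x_w)_w)=q'((y_w)_w)$, where $y_w=x_w$ if $w_1=0$, where $y_{100}=q((x_u)_u)$, and where $y_w=q((x_{u_1w_2w_3})_u)$ for the other three $w$. Substitution shows that $q''$ is good for $L_1\cup\{(c,b)\},L_2,L_3$. Doing this for each list in turn uses $O(|L_1||L_2||L_3|)$ compositions.

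Taking all pairs gives a $3$-cube polymorphism. Every variety with a $3$-cube term has a $3$-edge term \cite{bimmvw}, so a fixed composition yields a $3$-edge polymorphism. Proposition~\ref{edge} now finishes the case of two values.

In general we impose the prescribed values one at a time. Let $T_1$ be the set of solutions with the first prescribed value. It is stable in the set of all solutions, and $t\in\St(T_1)$. For every $x$ and $b\in P_x$, run the procedure above with the first prescription and $x=b$. Let $G'\subseteq T_1$ be the set of solutions found. Since $\St(T_1(x))\subseteq\St(P_x)$, we have $\St(T_1(x))\subseteq G'(x)$. By Lemma~\ref{basic}(3), $t(x)\in\St(\Sg G'(x))$. We may therefore continue with $G'$ in place of $G$.
\end{proof}

\section{Obstructions}\label{obssection}

Fix a nonempty standard $(2,3)$-instance. A \emph{factor over $x$} is a pair $y=(x,\sigma)$ such that $A_y=P_x/\sigma$ is subdirectly irreducible. Let $\mu_y$ be its monolith, let $\zeta_y$ be the preimage in $P_x$ of $(0:\mu_y)$, and let $Z_y=P_x/\zeta_y$. We call $y$ abelian if $\mu_y$ is; otherwise $Z_y=A_y$. Write $y\sim y'$ if both factors are abelian and $Z_y$ is matched with $Z_{y'}$. The relation induced by the instance between $A_y$ and $A_{y'}$ is denoted $R_{yy'}$.

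Factors over the same variable are ordered by inclusion of their congruences. The minimal elements of an upset $F$ of factors are its \emph{bottoms}. Let $T(F)$ consist of the tuples $r=(r_I)\in\prod_{1\leq|I|\leq3}R_I$ such that, for each $(x,\sigma)\in F$, the class $r_I(x)/\sigma$ is the same for all $I\ni x$. Let $T^*(F)$ consist of those tuples in $T(F)$ with every $r_I$ stable in $R_I$. Thus $T(\varnothing)$ is the whole product, while for the set of all factors we get the solutions.

An \emph{assignment} $\pi$ is defined on an upset of factors, takes values $\pi(y)\in\St(A_y)$, and respects the quotient maps between comparable factors. The pair $(F,\pi)$ is \emph{satisfiable} if some element of $T(F)$ agrees with $\pi$ on $F\cap\operatorname{dom}\pi$. We call $\pi$ \emph{consistent} if $(\operatorname{dom}\pi,\pi)$ is satisfiable. This means that each $R_I$ has an element agreeing with $\pi$.

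\begin{dfn}
An \emph{obstruction} is an unsatisfiable pair $(F,\pi)$ with $\operatorname{dom}\pi\subseteq F$ which is minimal under inclusion in both coordinates. It is a \emph{clash} if $F=\operatorname{dom}\pi$ has exactly two bottoms, both nonabelian. It is \emph{tame} if it is a clash, or if all the bottoms of $F$ and of $\operatorname{dom}\pi$ are related by $\sim$.
\end{dfn}

A factor $y\notin\operatorname{dom}\pi$ is \emph{next} for $\pi$ if all factors strictly above it are assigned. In that case put
\[N(\pi,y)=\{c\in A_y:(c,\pi(w))\in R_{yw}\text{ for all }w\in\operatorname{dom}\pi\}.\]

\begin{lem}\label{local}
Every obstruction with $F=\operatorname{dom}\pi$ is tame. Suppose $\pi$ is consistent and $y$ is next for $\pi$. Then $N(\pi,y)$ is nonempty and semistable. If $y$ is abelian, all its elements are stable. If $y$ is nonabelian, $\pi[y\mapsto c]$ is consistent for every $c\in\St(N(\pi,y))$.
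\end{lem}

\begin{proof}
An obstruction with $F=\operatorname{dom}\pi$ lies over one set $I$. It has at least two bottoms, and they give tight pins on $R_I$. So Lemma~\ref{pins} proves the first statement.

The values of $\pi$ above $y$ determine a stable element $E$ of $A_y/\mu_y$, and $N(\pi,y)\subseteq E$. Consistency on sets of three variables lets us apply Lemma~\ref{helly}, so $N(\pi,y)$ is nonempty. If $y$ is abelian, every element of $E$ is stable. If $y$ is nonabelian and $\pi[y\mapsto c]$ is inconsistent, then it contains a clash with bottoms $y$ and $w$. This means that $(c,\pi(w))\notin R_{yw}$.
\end{proof}

\begin{lem}\label{regular}
Suppose every obstruction $(F',\pi')$ with $F'\subseteq F$ is tame. Let $(F,\pi)$ be satisfiable, with $\operatorname{dom}\pi\subseteq F$.
\begin{enumerate}
\item If $y\in F$ is next and nonabelian, then $(F,\pi[y\mapsto c])$ is satisfiable for all $c\in\St(N(\pi,y))$.
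\item Some element of $T^*(F)$ agrees with $\pi$.
\item If $T^*(F)\subseteq T'\leq T(F)$, then $T^*(F)\subseteq\St(T')$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), an obstruction would have $y$ as a bottom of its assignment. It would be a clash, contrary to Lemma~\ref{local}. For (2), extend $\pi$ to $F$ one factor at a time, and then lift it to a stable element of each $R_I$.

For (3), let $r\in T^*(F)$, and fix its values at the factors in $F$ one at a time, from the top. Suppose the assignment $\pi$ has been fixed and $y$ is next. Consider the image in $A_y$ of the current fibre of $T'$. If $y$ is abelian, so is this image. Otherwise, by (1) and (2), it lies between $\St(N(\pi,y))$ and $N(\pi,y)$. In both cases the value of $r$ is stable in the image, so the next fibre is stable in the current one. The last fibre of $T(F)$ is a product of stable subuniverses of the $R_I$. Its stable elements include $r$ and lie in $T^*(F)$, so Lemma~\ref{basic}(3) finishes the proof.
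\end{proof}

We will assume the following condition.
\begin{enumerate}
\item[(B)] Let $y,y'$ be factors over one variable $x$, and put $\gamma=\zeta_y\wedge\zeta_{y'}$. Restrict the instance to the variables which carry $P_x/\gamma$. Then every $\gamma$-class contains the value at $x$ of a solution of this restriction.
\end{enumerate}
Block-minimality and irreducibility ask for a solution through every element. Condition (B) asks for only one in every class, and this is what will keep our recursion from branching.

\begin{thm}\label{tame}
If {\rm(B)} holds, every obstruction is tame.
\end{thm}

\begin{proof}
Take an obstruction which is not tame, with $F$ minimal. By Lemma~\ref{local} its assignment is not defined on all of $F$, so that assignment is consistent. Lemma~\ref{regular} applies to every smaller upset.

\smallskip
\emph{Claim 1. All bottoms of $F$ are related by $\sim$.}

There are at least two bottoms, since otherwise $F$ lies over one variable and every consistent assignment is satisfiable. Suppose $z_1\not\sim z_2$ are distinct bottoms, and put $F_i=F\setminus\{z_i\}$. We extend the assignment $\pi$ of the obstruction, keeping it consistent and keeping both $(F_i,\pi)$ satisfiable. Reaching all of $F$ will be a contradiction.

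Let $y\in F$ be next. If $y$ is nonabelian, any $c\in\St(N(\pi,y))$ will do. If $y$ is abelian, we may number the bottoms so that $y\neq z_1$ and $y\not\sim z_1$. Choose $c$ so that $(F_1,\pi')$ is satisfiable, where $\pi'=\pi[y\mapsto c]$. An obstruction contained in $(F_2,\pi')$ or in $(\operatorname{dom}\pi',\pi')$ would be tame. It would have to assign $y$ and to contain $z_1$, giving $y\sim z_1$. This proves the claim.

\smallskip
Let $z=(x_z,\sigma)$ be any bottom of $F$, and put $\widehat T=T(F\setminus\{z\})$. For $r\in\widehat T$, the elements $z_I(r)=r_I(x_z)/\sigma$ agree modulo $\mu_z$. So $r$ has a well defined \emph{class} in $Z_z$, and there are homomorphisms
\[\delta_I:\widehat T\to\partial A_z,\qquad\delta_I(r)=\delta(z_{\{x_z\}}(r),z_I(r)).\]
An element of class $K$ is in $T(F)$ exactly when $\delta_I(r)=0_K$ for all $I\ni x_z$. By Claim 1, $F$ lies over variables which carry $Z_z$. By (B), $T(F)$ has elements of every class. In particular, for stable $K$ the conditions $\delta_I(r)=0_K$ are pins on $\widehat T$.

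We will twice use the following \emph{thinning}. Suppose an unsatisfiable family becomes satisfiable when all its pins of the form $\delta_I$, or all those of the form $z_I$, are weakened. Weaken as many of these as possible while keeping the family unsatisfiable. Then discard pins until it is minimal. One of these pins remains unweakened, and it is tight provided its map to $Z_z$ is onto. Any other tight pin survives and remains tight.

\smallskip
\emph{Claim 2. Let $(F,\pi)$ be satisfiable with $\operatorname{dom}\pi\subseteq F\setminus\{z\}$. Let $r\in T^*(F\setminus\{z\})$ agree with $\pi$ and have class $K$. Then some element of $T(F)$ of class $K$ agrees with $\pi$.}

Since $r\in\St(\widehat T)$, the values of $\pi$ give pins on $\widehat T$. Add the pins $\delta_I=0_K$, and suppose the family is unsatisfiable. Thin it. A pin coming from $\pi$ remains, because $T(F)$ has an element of class $K$. By Lemma~\ref{pins}, this pin determines the class. Hence every element of $T(F)$ agreeing with $\pi$ has class $K$, and so satisfies the family. This is a contradiction.

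\smallskip
\emph{Claim 3. If $(F,\pi)$ is satisfiable, $\operatorname{dom}\pi\subseteq F$, and $y\in F$ is next, then $(F,\pi[y\mapsto c])$ is satisfiable for some stable $c$.}

We may assume that $y$ is nonabelian. By Claim 2 and Lemma~\ref{regular}(2), we may first extend $\pi$ to the factors of $Z_z$ over $x_z$. If this assigns $y$, we are done. Otherwise let $B$ be the set of elements of $\widehat T$ agreeing with $\pi$ away from $z$. Let $h=(z_I)_I$ if $z$ is assigned, and $h=(\delta_I)_I$ if it is not. Then $h(B)$ is abelian, and the elements of $T(F)$ agreeing with $\pi$ form a fibre $\Phi$ of $h|_B$.

Choose a minimal stable subuniverse $N'$ of $N(\pi,y)$ which contains the value at $y$ of a member of $\Phi$. Suppose $N''$ is a proper absorbing subuniverse of $N'$. By Lemma~\ref{regular}(1), the preimage of $N''$ in $B$ is nonempty. It absorbs the preimage of $N'$, so the two have the same image under $h$. It therefore meets $\Phi$, contrary to minimality. Thus $N'$ is absorption free. It must be a singleton, since otherwise it is covered by cuts. This proves the claim.

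\smallskip
Call $(\pi,u)$ \emph{bad} if it has the following three properties. The domain of $\pi$ is contained in $F$, and $u$ is a bottom of it which is not related by $\sim$ to the bottoms of $F$. Removing $u$ from $\pi$ makes $(F,\pi)$ satisfiable. The pair $(F,\pi)$ is unsatisfiable but contains no tame obstruction. By Claim 1, our obstruction provides a bad pair. Choose a bad pair with $\operatorname{dom}\pi$ as large as possible, and let $\pi_0$ be $\pi$ without $u$. Note that $\pi$ is consistent, and that $(F',\pi)$ is satisfiable for every upset $F'\subsetneq F$.

\smallskip
\emph{Claim 4. Every factor in $F$ over a variable not carrying $Z_u$ is assigned by $\pi$.}

Otherwise some such factor $y$ is next for both $\pi$ and $\pi_0$. By Claim 3, $(F,\pi_0[y\mapsto d])$ is satisfiable for some stable $d$. By maximality, $(F,\pi[y\mapsto d])$ contains a tame obstruction, which must assign both $u$ and $y$. As $y\not\sim u$, it is a clash. So $u$ and $y$ are nonabelian. Put
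\[M=R_{uy}\cap(N(\pi_0,u)\times N(\pi_0,y)).\]
By Lemma~\ref{local}, $M$ has stable elements $(c',d)$ and $(\pi(u),d')$. It is semistable in $R_{uy}$.

For stable $(c,e)\in M$, the assignment $\pi_0[u\mapsto c,y\mapsto e]$ is consistent. Hence $(F,\pi_0[u\mapsto c])$ is satisfiable if and only if $(F,\pi_0[y\mapsto e])$ is. Indeed, if exactly one were satisfiable, the double extension would give a larger bad pair.

The variable of $y$ does not carry $Z_u=A_u$, so the link congruence of $R_{uy}$ on $A_u$ contains $\mu_u$. Thus $c'$ and $\pi(u)$ are linked. Apply Lemma~\ref{paths} to the tolerance of $R_{uy}$ relating $(c_1,e_1)$ to $(c_2,e_2)$ when $(c_1,e_2),(c_2,e_1)\in R_{uy}$. It follows that $(c',d)$ can be changed into $(\pi(u),d')$ one coordinate at a time within $\St(M)$. Satisfiability propagates along this path, so $(F,\pi)$ is satisfiable. This contradiction proves the claim.

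\smallskip
Let $x$ be the variable of $u$, and let $z_0$ be a bottom of $F$ over $x$. Put $\gamma=\zeta_u\wedge\zeta_{z_0}$, and let $W$ be the set of variables carrying $P_x/\gamma$. By Claims 1 and 4, every factor in $F$ which is not over $W$ is assigned. Choose the bottom $z$ to be assigned if possible. Let $F'$ consist of the factors in $F\setminus\{z\}$ over $W$. We define a family of pins on $T(F')$, starting with the values of $\pi$ on $F'$.

Suppose $z$ is assigned. For each factor $y\in F\setminus F'$, and each $I$ which contains its variable and meets $W$, add the condition that $r_I$ has value $\pi(y)$ at $y$. By Claim 3, some element of $T^*(F)\subseteq T^*(F')$ agrees with $\pi_0$. Some element of $T^*(F')$ agrees with $\pi$ on $F'$. So all our conditions are pins, by Lemma~\ref{regular}(3). They are unsatisfiable, because the entries with $I\cap W=\varnothing$ are unconstrained in $T(F')$ and can be chosen to agree with $\pi$.

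Suppose no bottom is assigned. Then $F'=F\setminus\{z\}$. Take an element of $T^*(F')$ agreeing with $\pi$, let $K$ be its class, and add the pins $\delta_I=0_K$. Again the family is unsatisfiable.

In both cases, weakening the pin at $u$ makes the family satisfiable; in the second case this is Claim 2 for $\pi_0$. Weakening all the pins $z_I$, or all the pins $\delta_I$, also makes it satisfiable. Let $T_W\subseteq T(F')$ consist of the tuples whose entries agree at every variable of $W$. By (B), it maps onto $P_x/\gamma$. On $T_W$, the map to $Z_z$ given by any of our pins $z_I$ or $\delta_I$ is, up to matching, the map to $P_x/\zeta_{z_0}$. So after thinning, the pin at $u$ and one abelian pin at $z$ are both tight. By Lemma~\ref{pins}, $u$ is abelian and the two centralizers coincide. Restricting them to $T_W$ gives $\zeta_u=\zeta_{z_0}$. Hence $u\sim z_0$, a contradiction.
\end{proof}

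\section{The algorithm when a polymorphism is given}\label{givensection}

\begin{lem}\label{glue}
There is a polynomial time algorithm which, given a nonempty standard $(2,3)$-instance and a Siggers polymorphism, either fails or returns a solution. It does not fail if the instance has a solution and satisfies {\rm(B)}.
\end{lem}

\begin{proof}
List the variables as $x_1,\dots,x_n$, and let $F_j$ consist of all factors over $x_1,\dots,x_j$. Then $T(F_j)$ is the solution set of a binary instance with a variable for each $r_I$ and each $r_I(x)$. We construct sets $G_j\subseteq T(F_j)$, starting with a set $G_0$ of polynomial size which projects onto every $R_I$.

Given $G_j$, apply Proposition~\ref{witness} once for each $I$, each $a\in R_I$ and each $c\in P_{x_{j+1}}$. Prescribe $r_I=a$, and $r_{I'}(x_{j+1})=c$ for all $I'\ni x_{j+1}$. Let $G_{j+1}$ be the set of tuples returned. Fail if it is empty, and otherwise continue. Any element of $G_n$ gives a solution.

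Suppose the instance is solvable and satisfies (B). By Theorem~\ref{tame}, Lemma~\ref{regular} applies to each $F_j$. Assume inductively that $G_j(I)\supseteq T^*(F_j)(I)$ for all $I$. Apply Lemma~\ref{regular}(3) to $T(F_j)\cap\prod_I\Sg G_j(I)$. It shows that every $r\in T^*(F_{j+1})$ has $r_I\in\St(\Sg G_j(I))$ for all $I$. So each call whose prescriptions are met by such an $r$ succeeds, and the induction continues. Finally $T^*(F_n)\neq\varnothing$ by Lemma~\ref{regular}(2).
\end{proof}

There may be exponentially many factors, but they have few centralizers. For distinct $c,d\in P_x$, let $\zeta_{cd}$ relate $a$ and $b$ when, for every binary polynomial $p$,
\[\operatorname{Cg}(p(a,c),p(a,d))=\operatorname{Cg}(c,d)\iff\operatorname{Cg}(p(b,c),p(b,d))=\operatorname{Cg}(c,d).\]
This is a congruence, and it can be computed by generating subalgebras of $P_x^4$. Given a factor $y=(x,\sigma)$, let $\sigma^*$ be the upper cover of $\sigma$. Choose $(c,d)\in\sigma^*\setminus\sigma$ with $\operatorname{Cg}(c,d)$ minimal. A polynomial image of $(c,d)$ generates $\operatorname{Cg}(c,d)$ exactly when it is outside $\sigma$. So $\zeta_y=\zeta_{cd}$ by Lemma~\ref{centralizer}.

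\begin{thm}\label{given}
An instance which is given with a Siggers polymorphism can be solved in time polynomial in the sizes of the instance and its domains.
\end{thm}

\begin{proof}
For each variable we keep a set of \emph{marked} values, containing every value it takes in a solution. Initially all values are marked. If some variable has no marked value, we answer no. It suffices to show how to find, in polynomial time, either a solution or a marked value which can be unmarked.

A \emph{context} is a binary instance on a nonempty subset $Y$ of the variables, together with sets $L_y$ of marked values which are not all empty, having the following property. If a solution of the input takes a value in $L_y$ at one $y\in Y$, then it does so at every $y\in Y$, and its restriction solves the context. The input with all its marked values is a context.

To \emph{test} a context, restrict its domains to $\Sg L_y$ and establish $(2,3)$-consistency. If an element of some $L_y$ is removed, it can be unmarked, and we are done. Otherwise $P_y=\Sg L_y$ for all $y$, and we run the algorithm of Lemma~\ref{glue}.

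We first test the input, and are done unless that algorithm fails. Suppose it has failed on the current context. For each variable $x$ and each congruence $\gamma=\zeta_{cd}\wedge\zeta_{c'd'}\neq1$ of $P_x$, let $W$ be the set of variables carrying $P_x/\gamma$. Each $\gamma$-class meeting $L_x$ determines a proper subuniverse $K_y$ of $P_y$ for every $y\in W$. The restriction to $W$, with the sets $L_y\cap K_y$, is a context. Test all of these contexts. If the algorithm fails on any of them, make one such context current and discard the others. This decreases the largest domain size, so it happens at most $|D|$ times.

Otherwise each test returns a solution. For each $x$ and $\gamma$, the classes meeting $L_x$ generate $P_x/\gamma$. Hence the solutions we found generate solutions on $W$ through every $\gamma$-class. So the current context satisfies (B) for all $\gamma\neq1$. If it had a solution, it would satisfy (B) for $\gamma=1$ as well, and the algorithm of Lemma~\ref{glue} would not have failed. Therefore it has no solution, and all the values in its sets $L_y$ can be unmarked.
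\end{proof}

\section{A proof of Theorem~\ref{mainthm}}\label{mainsection}

Let $\bbD$ have at most binary relations and a Siggers polymorphism $s$, which we do not know. We will construct a Siggers polymorphism in polynomial time. This proves the theorem. For (1), run the construction with a time limit and check its output. For (2), follow it with Theorem~\ref{given}. In this section, subuniverses, congruences and stability refer to the unknown algebra $(D;s)$.

\subsection{Closed relations}
Fix a constant $k$ exceeding the number of variables in the finitely many primitive positive formulas used below. For each $J\subseteq D^4$ with $|J|\leq k$, we maintain a subuniverse $S_J$ of $D^J$ containing $s|_J$. Initially it consists of the partial operations which violate neither idempotence nor the Siggers identity. We always prune these sets so that $S_J$ restricts onto $S_{J'}$ for $J'\subseteq J$.

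A relation $R$ of arity at most $k$ is \emph{closed} if $g(r_1,\dots,r_4)\in R$ whenever $r_1,\dots,r_4\in R$ and $g\in S_J$, where $J$ is the set of columns of these four tuples. A relation on quotients is closed if its preimage is. Closed relations are subuniverses. They include equality and the singletons. Because of the pruning, they are preserved by primitive positive definitions with at most $k$ variables. We can compute the closed relation or closed equivalence relation generated by a set of tuples, and hence maximal chains of closed equivalence relations.

Suppose the construction computes a relation of arity at most $k$ which is known to be a subuniverse but is not closed. We then delete the maps violating it from the relevant $S_J$, prune, and start again. This keeps the stated properties of the $S_J$, and it can happen only polynomially many times. \emph{We may therefore assume that the relations of $\bbD$, the sets $S_J$, and all subuniverses of bounded arity computed below are closed.}

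\subsection{The induction}
For $\bar a\in D^4$, let $\langle\bar a\rangle$ be the least closed set containing its entries. List these sets in order of size, and fix one of them, $B$. Call $\bar a$ \emph{old} if $\langle\bar a\rangle$ precedes $B$, and \emph{new} if $\langle\bar a\rangle=B$. For a closed equivalence relation $\theta$ on $B$, let $Q(\theta)$ be the following instance. Its variables are the old and new tuples. A solution gives an element to each old tuple and a $\theta$-class to each new tuple. On every set $J$ of at most three variables it must agree with a member of $S_J$. The operation $s$ shows that a solution exists.

A solution of $Q(0)$ gives a solution of $Q(1)$ for the next set in the list, and $Q(1)$ is trivial for the first set. For the last set, a solution of $Q(0)$ is a Siggers polymorphism. So it suffices to solve $Q(\theta')$ given a solution $f$ of $Q(\theta)$, where $\theta'$ is maximal among closed equivalence relations strictly below $\theta$. Put $A=B/\theta'$ and $\mu=\theta/\theta'$. The only closed equivalence relations below $\mu$ are $0$ and $\mu$.

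By fixing values one at a time, it is enough to \emph{decide} any instance obtained from $Q(\theta')$ by shrinking its constraints to closed relations $R_I$, for $1\leq|I|\leq3$. We always prune so that $R_I$ projects onto $R_{I'}$ for $I'\subseteq I$, and we answer no if a relation becomes empty. A new variable $z$ is \emph{special} if $R_{\{z\}}=A$. Let $T\leq\prod R_I$ consist of the tuples whose entries agree modulo $\mu$ at special variables, and agree exactly at all others. The solutions are the elements of $T$ satisfying the \emph{equations} $r_I(z)=r_{I'}(z)$ for special $z$. Each equation has an associated homomorphism $w:T\to\mu$, given by $w(r)=(r_I(z),r_{I'}(z))$.

\begin{lem}\label{oracle}
In polynomial time we can find $r,r'\in T$ satisfying a given list of conditions of the following kinds, or determine that there are none:
\begin{enumerate}
\item equalities $r_I=r'_I$;
\item conditions $r_I(z)\in K$, where $K$ is a proper closed subset of $A$, and equations between entries so restricted, and the same for $r'$;
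\item prescribed values for entries of $r$ and $r'$.
\end{enumerate}
\end{lem}

\begin{proof}
Replace each $R_I$ by its preimage in $D^I$. Given four of its tuples, each column is old or new. Choose $g\in S_J$ agreeing with $f$ on the set $J$ of columns, and apply it. The result is in $R_I$ because $R_I$ is closed. Quadruples related by the Siggers identity have the same values of $f$ on their columns, so we may use the same result for them. This defines a Siggers operation on each $R_I$.

Columns at nonspecial variables are old, and so are columns from the preimage of a set $K$ as in (2). On old columns our operations equal $f$, and on new ones they agree with $f$ modulo $\theta$. Since $f$ agrees with a member of $S_J$ on any two columns, and $\theta$, $\theta'$ and $K$ are closed, our operations preserve the constraints of $T$ and the listed conditions. Apply Theorem~\ref{given}.
\end{proof}

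By trying all values, we may also impose any condition on a bounded number of entries, and compute projections onto a bounded number of entries.

Call $\beta\subseteq\mu\times\mu$ \emph{balanced} if, for $(w,w')\in\beta$, the pair $w$ is diagonal exactly when $w'$ is. This is the defining property of Zhuk's bridges \cite{zhuk}. There is a largest closed balanced equivalence relation $\Delta$ on $\mu$. We compute it by testing the closed equivalence relation generated by each pair. It contains every closed balanced relation which is reflexive and symmetric. Put
\[\zeta=\{(a,b):((a,a),(b,b))\in\Delta\}.\]
This is a closed equivalence relation, and it centralizes $\mu$. There are three cases.

\subsection{The case $\mu\nleq\zeta$}
Replace each $R_I$ by the projection of $T$, and repeat until nothing changes. No solutions are lost. We show that there is a solution if the relations are nonempty.

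Now $T$ is subdirect. A stable element of $T$ gives stable values to all variables, in $A/\mu$ for the special ones, which lie in the image of every $R_I$. We refine the special values to stable elements of $A$ one at a time, keeping this property. Let $z$ have value $E\in A/\mu$. The link congruences of the binary relations at $z$ are closed. So Lemma~\ref{helly} gives a stable $c\in E$ compatible with each other value.

Suppose that $c$ and two other values $a,b$ violate the image $R$ of a ternary constraint. There is $c_0\in E$ with $(c_0,a,b)\in R$. Let $\lambda'$ be the link congruence of the third coordinate against the first two. By Lemma~\ref{rect}(2), $(c,a,b/\lambda')$ is not in the relation obtained by factoring out $\lambda'$. In that relation, let $\lambda$ be the link congruence of the first coordinate against the last two. The same lemma gives $(c,c_0)\notin\lambda$. As $\lambda$ is closed, $\lambda\wedge\mu=0$.

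Let $\beta$ consist of the pairs $((c_{11},c_{12}),(c_{21},c_{22}))\in\mu\times\mu$ for which there are $x_1,x_2,y_1,y_2$ with all $(c_{ij},x_i,y_j)\in R$. If $c_{11}=c_{12}$, then $(y_1,y_2)\in\lambda'$, so $(c_{21},c_{22})\in\lambda\wedge\mu=0$. Thus $\beta$ is closed, symmetric and balanced. It is reflexive on its projection $\rho$, which is a closed tolerance containing $(c,c_0)$. Also $((c,c),(c_0,c_0))\in\beta$.

For a term $t$, tuples $\bar u$ and $\bar v$ related by $\rho$, and $((d,d),(d',d'))\in\beta$, balance gives
\[t(d,\bar u)=t(d,\bar v)\iff t(d',\bar u)=t(d',\bar v).\]
The transitive closure of the set of these pairs $(d,d')$ is closed and contains $(c,c_0)$, so it contains $\mu$. Hence the equivalence holds for all $(d,d')\in\mu$. The subalgebra generated by a pair in $\rho$ has its square inside $\rho$, so it is abelian, and $m$ is Maltsev on it. If $d\mathrel\rho d'\mathrel\rho d''$, then
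\[d=m(d,d',d')\mathrel\rho m(d',d',d'')=d''.\]
Thus $\rho$ is an equivalence relation, so $\rho=\mu$ and $\beta\subseteq\Delta$. This gives $(c,c_0)\in\zeta$ and hence $\mu\leq\zeta$, a contradiction.

\subsection{The case $\mu\leq\zeta\neq1$}
Here $\mu$ is abelian, so every closed reflexive subrelation of $\mu$ is $0$ or $\mu$. Put two special variables in the same \emph{group} if their constraint induces a bijection of $A/\zeta$. For a set $W$ of special variables, let $T_W$ consist of the elements of $T$ satisfying the equations at $W$. In an element of $T$, the $\zeta$-class at one variable determines the classes throughout its group. By trying all classes, we can therefore use Lemma~\ref{oracle} with any equations from two groups.

For all groups $W,W'$, replace each $R_I$ by the projection of $T_{W\cup W'}$, and do the same with $T$. Repeat, updating the special variables and groups, until nothing changes. Suppose the relations are nonempty. All these algebras are now subdirect.

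Order the sets $I$, and choose a maximal chain of closed equivalence relations on each $R_I$. A \emph{prefix map} has the form
\[\varphi(r)=(r_{I_1},\dots,r_{I_{j-1}},r_{I_j}/\alpha),\]
where $\alpha$ is in the chain for $R_{I_j}$. Order the equations in each group. For distinct groups $W,W'$, let $T_{l,l'}$ be defined by the first $l$ equations of $W$ and the first $l'$ equations of $W'$. Let $w$ and $w'$ be the homomorphisms associated with the last of these in each group. For all choices of these data, with $l,l'\geq1$, we compute
\begin{align*}
\tau&=\{(r_{I_j},r'_{I_j}):r,r'\in T_W,\ \varphi(r)=\varphi(r')\},\\
\beta&=\{(w(r),w'(r')):r\in T_{l-1,l'},\ r'\in T_{l,l'-1},\ \varphi(r)=\varphi(r')\}.
\end{align*}
So we may assume they are closed. We show that there is then a solution.

\smallskip
\emph{Claim. If $p$ has stable coordinates and lies in $\varphi(T_W)\cap\varphi(T_{W'})$, then it lies in $\varphi(T_{W\cup W'})$.}

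Otherwise choose $(l,l')$ minimal with $p\notin\varphi(T_{l,l'})$, and consider the corresponding $\beta$. Let $\rho$ be the set of first coordinates of those elements of $\beta$ whose second coordinate is diagonal. It is closed and reflexive. Suppose $\rho=\mu$.

For a congruence $\gamma\leq\mu$, let $T^\gamma=\{r\in T_{l-1,l'}:w(r)\in\gamma\}$. Choose a covering pair $\gamma'<\gamma$ with $p\in\varphi(T^\gamma)\setminus\varphi(T^{\gamma'})$. Let $\sigma$ be maximal among congruences containing $\gamma'$ but not $\gamma$. Then $\sigma\wedge\gamma=\gamma'$, and $A/\sigma$ is subdirectly irreducible with monolith $(\sigma\vee\gamma)/\sigma$. This monolith is abelian, because $\mu$ is abelian and perspective prime quotients have the same type \cite[Lemma 6.2 and Chapter 7]{hm}. The image of $\gamma$ is a nontrivial reflexive subuniverse of the monolith, so it is the whole monolith. Since $\rho=\mu$, the relation
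\[\{(\delta(w(r)/\sigma),\varphi(r)):r\in T^\gamma\}\]
projects onto $\partial(A/\sigma)$, and some element not of the form $0_K$ is linked to one of that form. Its link congruence therefore contains the monolith of $\partial(A/\sigma)$. The element $p$ has a stable neighbour. By Lemma~\ref{rect}(1), $p$ is adjacent to the element $0_K$ in the same monolith class. So $p\in\varphi(T^{\gamma'})$, a contradiction.

Hence $\rho=0$, and by symmetry $\beta$ is balanced. Its two projections are reflexive, and $p$ shows that they are nontrivial, so both equal $\mu$. Therefore $\beta\circ\Delta\circ\beta^{-1}$ and $\beta^{-1}\circ\Delta\circ\beta$ are contained in $\Delta$. Let $z$ and $z'$ be the variables of the two equations. Since $T_{W\cup W'}$ is subdirect, $\beta$ contains $((a,a),(b,b))$ for all $(a,b)\in R_{\{z,z'\}}$. So this constraint induces a bijection of $A/\zeta$, contrary to $W\neq W'$. This proves the claim.

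\smallskip
We now build a tuple by refining a stable prefix $p$ which lies in $\varphi(T_W)$ for every group $W$. Let $\alpha'$ be the next relation below $\alpha$ in the chain. Apply Lemma~\ref{helly} to the algebra $R_{I_j}/\alpha'$, its congruence $\alpha/\alpha'$, and the relations
\[\{(r_{I_j}/\alpha',\varphi(r)):r\in T_W\}.\]
Their link congruences are $0$ or $\alpha/\alpha'$, because the relations $\tau$ are closed. The claim supplies the pairwise intersections. So $p$ can be refined. At the end we have a tuple in every $T_W$, which is a solution.

\subsection{The case $\zeta=1$}
By Proposition~\ref{difference}, $V=\mu/\Delta$ is a quotient of an affine algebra, so it is affine. Write $[a,b]$ for the class of $(a,b)$, and take the diagonal as zero. Applying $m$ gives $[a,b]+[b,c]=[a,c]$. This rule determines the addition table. Indeed, the relation $\{([a,b],a):(a,b)\in\mu\}$ is linked. By Lemma~\ref{rect}(1), for each stable $a$ every element of $V$ has the form $[a,b]$, and $b$ is again stable.

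Let $h:T\to V^n$ list the classes of $w(r)$ for all $n$ equations. We must decide whether $0\in h(T)$. We may assume $T\neq\varnothing$, and then $h(T)$ is a coset of a subgroup. We find generators for it using witnessing pairs as in \cite{bd}. For each $j$ and each $a,b\in R_{I_j}$, use Lemma~\ref{oracle} to find, if possible, $r,r'\in T$ which agree before position $j$ and have values $a,b$ there.

Let $L_j$ be the set of differences $h(r)-h(r')$ for $r,r'\in T$ agreeing in the first $j$ positions. It is a subuniverse containing $0$, so it is a subgroup whose cosets form a congruence. For $r,r'$ agreeing before position $j$, relate the coset $h(r)-h(r')+L_j$ to the pair $(r_{I_j},r'_{I_j})$. Take $a$ stable in the $j$th projection of $T$. The only neighbour of the stable pair $(a,a)$ is $L_j$. By Lemma~\ref{rect}(1), no other coset is linked to $L_j$. The link congruence on the affine algebra $L_{j-1}/L_j$ is therefore trivial, so each pair determines its coset.

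It follows that the differences of the chosen pairs at position $j$, together with $L_j$, generate $L_{j-1}$. Hence all the chosen differences generate $L_0$. For any $r\in T$, there is a solution if and only if $h(r)\in L_0$. This is a subgroup membership test in $V^n$, which takes polynomial time. The proof of Theorem~\ref{mainthm} is complete. \qed

\section{A proof of Corollary~\ref{maincor}}\label{corsection}

Use Theorem~\ref{mainthm}(1) to test for an idempotent Taylor polymorphism, and answer no if there is none. Otherwise introduce a variable for each entry in the tables of the desired operations. Preservation of the relations of $\bbD$, idempotence, and the identities in $\Sigma$ are expressed by polynomially many constraints. These use only the relations of $\bbD$, equality and singletons, all of which are preserved by the polymorphism we found. So Theorem~\ref{mainthm}(2) solves the resulting instance. \qed

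\section{Concluding remarks}

Unless ${\bf P}={\bf NP}$, idempotence cannot be dropped from either part of Theorem~\ref{mainthm}. For the first part this is a result of Chen and Larose \cite{cl}. For the second, we use a construction in the same spirit. Let $G$ be a graph with a $3$-colouring $c$ which is not given to us. Take the domain $V(G)\times\{1,2,3\}$, with a relation $\{((u,i),(v,j)):i\neq j\}$ for each edge $uv$. Send a quadruple to $(v,c(v))$, where $v$ is the least vertex occurring in it. This is a polymorphism satisfying the Siggers identity. A solution of the instance which applies each relation to its own edge gives a $3$-colouring of $G$.

The example concerns finding a solution. It says nothing about deciding whether one exists when the structure is not a core, and that form of the uniformity question remains open. We have also made no attempt to keep our exponent small.

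\begin{probs}\hspace{1cm}
\begin{enumerate}
\item Can instances be decided in polynomial time when $\bbD$ is part of the input and only the core of $\bbD$ is promised to have an idempotent Taylor polymorphism?
\item How small can the exponent in Theorem~\ref{given} be made?
\end{enumerate}
\end{probs}

\end{document}
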